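\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Constant of Behrend Is Optimal for\\ Convex Constructions of Progression-Free Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1946 Behrend used the integer points of a sphere to build subsets of $\{1,\ldots,N\}$ that have no arithmetic triple and have $N\cdot 2^{-(2\sqrt2+o(1))\sqrt{\log_2 N}}$ elements. Elkin replaced the sphere by a larger set in convex position, and gained a factor of $\Theta(\sqrt{\log N})$.

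We show that no choice of a set in convex position, of its dimension, or of a carry-free encoding can improve the constant $2\sqrt2$. This follows from a sharp bound on sumsets: every set $A$ of $n$ points in convex position, in any dimension, satisfies
$$|A+A|~\ge~ n\cdot 2^{(2\sqrt2-o(1))\sqrt{\log_2 n}}~.$$
The spheres of Behrend attain this bound. Our main tool is an extension of Andrews' theorem on lattice polytopes from the whole grid to sums of two sparse subsets of the grid.
\end{abstract}

\section{Introduction}

Write $\nu(N)$ for the maximum size of a \emph{progression-free} subset of $\{1,\ldots,N\}$, that is, of a subset in which no element is the average of two others. The study of $\nu(N)$ goes back to Erd\H{o}s and Tur\'an \cite{ET}. Behrend \cite{Beh} proved that
\begin{equation}\label{eq:beh}
\nu(N)~\ge~N\cdot 2^{-(2\sqrt2+o(1))\sqrt{\log N}}~,
\end{equation}
and Elkin \cite{Elk} improved his bound by a factor of $\Theta(\sqrt{\log N})$.

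Both constructions take a set of vectors in \emph{convex position} (every vector is a vertex of the convex hull), and encode it by integers so that no carries occur. We say that a set $S$ of integers is of \emph{convex type} if there are a dimension $d$ and a one-to-one map $\phi:S\to\R^d$ such that $\phi(S)$ is in convex position, and
$$a+b=a'+b'\quad\mbox{implies}\quad\phi(a)+\phi(b)=\phi(a')+\phi(b')\qquad(a,b,a',b'\in S)~.$$
Every such set is progression-free. Elkin's result shows that the sphere is not the best choice of $\phi(S)$, and so it raises the question of how much a better choice can give.

The constant $2\sqrt2\approx2.828$ in (\ref{eq:beh}) was lowered only in 2024, by Elsholtz, Hunter, Proske and Sauermann \cite{EHPS}, and it was recently brought below $2.607$ by Elsholtz and Roth \cite{ER}. These constructions allow sums to wrap around a torus. They leave open whether convexity alone can improve the constant. In the opposite direction, Raghavan \cite{Rag3}, building on Kelley and Meka \cite{KM}, proved that $\nu(N)\le N\cdot2^{-(\log N)^{1/6-o(1)}}$.

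In this paper we determine the best constant for sets of convex type. For such a set $S\subseteq\{1,\ldots,N\}$ the set $A=\phi(S)$ satisfies $|A+A|<2N$. Hence it is enough to find how small the sumset of a set in convex position can be. We solve this problem under a weaker hypothesis. Call $A\subseteq\R^d$ \emph{$t$-convexly independent} if no point of $A$ is a convex combination, with rational coefficients, of at most $t$ other points of $A$. A set in convex position has this property for every $t$.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is $n_0$ such that for all $n\ge n_0$ and all $d$, every $(\log n)^\eta$-convexly independent set $A\subseteq\R^d$ of size $n$ satisfies
$$|A+A|~\ge~n\cdot2^{(2\sqrt2-\eta)\sqrt{\log n}}~.$$
\end{theorem}

\begin{corollary}\label{cor:main}
The minimum of $|A+A|$ over all sets of $n$ points in convex position, in all dimensions, is $n\cdot2^{(2\sqrt2+o(1))\sqrt{\log n}}$. The largest subset of $\{1,\ldots,N\}$ of convex type has $N\cdot2^{-(2\sqrt2+o(1))\sqrt{\log N}}$ elements.
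\end{corollary}

Thus Elkin's approach can affect only the $o(1)$ term, and any improvement of the constant has to leave the class of sets of convex type. Our result gives no new bound on $\nu(N)$ itself.

The small sumsets and difference sets of Behrend's spheres were exploited by Erd\H{o}s, F\"uredi, Pach and Ruzsa \cite{EFPR}, by Stanchescu \cite{Sta}, and by Pach \cite{Pach}, in their work on point sets with no collinear triple. Lower bounds for such sets follow from upper bounds on $\nu(N)$ by an inequality of Ruzsa \cite{Ruz}. With \cite{Rag3} this gives $|A+A|\ge n\cdot 2^{(\log n)^{1/6-o(1)}}$. By \cite{EHPS}, no argument that uses only progression-freeness can reach the constant $2\sqrt2$.

Our starting point is Raghavan's bound in the Freiman--Ruzsa theorem \cite{RagF}, which by itself leads to the exponent $1/2-o(1)$ in place of $1/6-o(1)$. It places a large part of $A$ in a box. Think of this box as having dimension $D$ and side $M$, with $M^D\approx n$. A Brunn--Minkowski argument shows that adding $A$ to itself gains a factor of $2^D$. We show that convexity gains a further factor of $M^{2-o(1)}$, and $D+2\log M\ge2\sqrt{2D\log M}$.

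The second factor is the main difficulty. By a theorem of Andrews \cite{And}, a set in convex position in a grid of large fixed dimension has density at most about $M^{-2}$. This would suffice if $A+A$ filled the box. However, the density that \cite{RagF} provides is smaller than any fixed power of $M$, and $A+A$ may be very sparse too. We prove that the bound $M^{-2+o(1)}$ remains valid when density is measured with respect to the sum of two arbitrary sparse sets (Theorem \ref{thm:rect}).

\section{Preliminaries}\label{sec:prel}

All logarithms are to base $2$. A \emph{body} is a compact convex set that is symmetric about the origin. It may be of lower dimension than the ambient space, and its volume is then taken in its linear span. All ellipsoids are bodies in this sense.

\begin{lemma}\label{lm:cover}
Let $C'\subseteq C\subseteq\R^r$ be bodies with the same span. The integer points of any translate of $C$ can be covered by at most $5^r\,\Vol(C)/\Vol(C')$ translates of $C'\cap\Z^r$.
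\end{lemma}

\begin{proof}
Take a maximal family of disjoint translates of $C'/4$ with centers in $C$. They lie in $\frac54C$, which bounds their number. The concentric translates of $C'/2$ cover $C$. Two integer points in a translate of $C'/2$ differ by a point of $C'$.
\end{proof}

We use three known results. The first is the theorem of Raghavan, which we state for the torsion-free group $\R^d$.

\begin{theorem}[\cite{RagF}]\label{thm:rag}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $A\subseteq\R^d$ be finite, let $|A+A|\le K|A|$, and put $\ell=C_\delta(\log 2K)^{1+\delta}$. Then there are $\rho\le\ell$, a full-dimensional body $C\subseteq\R^\rho$, and a homomorphism $\varphi:\Z^\rho\to\R^d$, such that $|\varphi(C\cap\Z^\rho)|\le2^\ell|A|$, and $A$ is covered by at most $2^\ell$ translates of $\varphi(C\cap\Z^\rho)$.
\end{theorem}

The second is an inequality of Henk \cite{Henk}. If an $r$-dimensional body $C$ has successive minima $\lambda_1,\ldots,\lambda_r$ with respect to a lattice $\Lambda$ of rank $r$, then
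\begin{equation}\label{eq:henk}
|C\cap\Lambda|~\le~2^r\prod_{i=1}^r(2/\lambda_i+1)~.
\end{equation}

The third is the existence of self-concordant barriers (\cite{NN}, Theorem 2.5.1; for the properties below see \cite{Nes}, Sections 4.1 and 4.2). Let $\Omega$ be a compact convex set with non-empty interior in a Euclidean space of dimension at most $k$. There are a number $1\le\vartheta=O(k)$ and a convex function $\Phi$ on the interior of $\Omega$, with positive definite Hessian, such that the following holds. Put $\|w\|_u^2=\ip{\nabla^2\Phi(u)w}{w}$, and let $D_u=\{w:\|w\|_u\le1\}$ be the \emph{Dikin ellipsoid} at $u$. For all interior points $u,u'$ and all $z\in\Omega$, with $r=\|u'-u\|_u$:
\begin{itemize}
\item[(B1)] $u+D_u\subseteq\Omega$.
\item[(B2)] If $r<1$, then $(1-r)D_u\subseteq D_{u'}\subseteq(1-r)^{-1}D_u$.
\item[(B3)] $\ip{\nabla\Phi(u')-\nabla\Phi(u)}{u'-u}\ge r^2/(1+r)$.
\item[(B4)] $\ip{\nabla\Phi(u)}{z-u}\le\vartheta$.
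\item[(B5)] If $\ip{\nabla\Phi(u)}{z-u}\ge0$, then $\|z-u\|_u\le3\vartheta$.
\end{itemize}

\section{Behrend Construction}\label{sec:beh}

We recall the construction of \cite{Beh}, and deduce Corollary \ref{cor:main} from Theorem \ref{thm:main}.

The squared norm takes at most $ky^2$ values on $\{0,\ldots,y-1\}^k$. Hence some sphere contains a set $A_{k,y}$ of at least $y^{k-2}/k$ points of this grid. This set is in convex position, and its sumset has at most $(2y)^k$ elements.

Given $n$, let $k=\lceil\sqrt{2\log n}\,\rceil$ and $y=\lceil(kn)^{1/(k-2)}\rceil$, and let $A$ consist of $n$ points of $A_{k,y}$. Then $2\log y=(1+o(1))\sqrt{2\log n}$ and $y^{k-2}=(1+o(1))kn$. Consequently,
$$|A+A|~\le~2^k\cdot y^2\cdot y^{k-2}~=~n\cdot2^{(2\sqrt2+o(1))\sqrt{\log n}}~.$$
Together with Theorem \ref{thm:main}, this proves the first part of the corollary.

Given $N$, let $k=\lceil\sqrt{2\log N}\,\rceil$ and $y=\lfloor N^{1/k}/2\rfloor$. Encode $v\in A_{k,y}$ by the integer $1+\sum_iv_i(2y)^{i-1}$. The sum of two codes determines the sum of the two vectors, so the codes form a set of convex type of the size given in (\ref{eq:beh}). Elkin's set is of convex type as well. Indeed, each vector $b$ that survives the deletions in \cite{Elk} satisfies $\ip ab<\ip bb$ for every other integer point $a$ of the ball.

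Conversely, let $S\subseteq\{1,\ldots,N\}$ be of convex type, with $n=|S|\ge N\cdot2^{-3\sqrt{\log N}}$. Then $\log n=(1-o(1))\log N$, and by Theorem \ref{thm:main},
$$2N~>~|S+S|~\ge~|\phi(S)+\phi(S)|~\ge~n\cdot2^{(2\sqrt2-o(1))\sqrt{\log N}}~.$$
This proves the second part.

\section{Our Lower Bound}\label{sec:our}

In this section we prove Theorem \ref{thm:main}. We rely on the following estimate, whose proof is postponed to Section \ref{sec:rect}.

\begin{theorem}\label{thm:rect}
For every $0<\eps<1$ there are $0<c<1$ and $k_0$ such that the following holds for all $k\ge k_0$ and $M\ge2^{k^2}$. Let $U\subseteq\Z^k$ be a finite set in convex position. Let each of $X,Y\subseteq\Z^k$ lie in a cube of side $M$ and have at least $M^{k-k^c}$ elements. Then
$$|\{(x,y)\in X\times Y:x+y\in U\}|~\le~M^{-2+\eps}\,|X|\,|Y|~.$$
\end{theorem}

Fix $0<\eta<1$, let $\eps=\eta/3$, and let $c$ be given by Theorem \ref{thm:rect}. Let $A$ be as in Theorem \ref{thm:main}, with $n$ large in terms of $\eta$. Write $L=\sqrt{\log n}$ and $K=|A+A|/n$. We may assume that $K\le2^{3L}$. Set
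$$\zeta=\min\{\eta,1/4\},\quad k=\lfloor L^\zeta\rfloor,\quad\beta=c\zeta/10,\quad R=L^{1+5\beta},\quad J=\lceil L^{3\beta}\rceil,\quad s=4^{J+1}~.$$
Observe that $kR=o(L^2)$.

We first cover $A$ by translates of a box that remains proper after dilation by $s$. The removal of short relations in the proof follows Bilu \cite{Bilu}.

\begin{lemma}\label{lm:box}
There are $r\le L^{1+\beta}$, positive integers $N_1,\ldots,N_r$, and a homomorphism $\psi:\Z^r\to\R^d$, such that the boxes $Q(t)=\{x\in\Z^r:|x_i|\le tN_i\mbox{ for all }i\}$ satisfy:
\begin{itemize}
\item[(i)] $\psi(x)\ne0$ for every non-zero $x\in Q(s)$.
\item[(ii)] $|Q(s)|\le2^Rn$.
\item[(iii)] $A$ is covered by at most $T=2^{L^{1+2\beta}}$ translates of $\psi(Q(2))$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:rag} with $\delta=\beta/2$, so that $\rho\le\ell\le L^{1+\beta}$. Since $2^\ell<n$, we have $\rho\ge1$. Regard $C$ as the unit ball of a norm. Suppose that the kernel of $\varphi$ contains a non-zero vector $w$ of norm at most $s$. As $\R^d$ is torsion-free, we may take $w$ primitive. Pass to the quotient by the line through $w$, with the quotient lattice, norm and homomorphism. By rounding along $w$, a vector of norm $t$ in the new lattice lifts to a vector of norm at most $t+s$ in the old one.

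After at most $\rho$ such steps we reach a lattice $\Lambda$, a unit ball $C'$, and a homomorphism $\varphi'$ that vanishes at no non-zero point of $sC'\cap\Lambda$. Moreover,
$$\varphi(C\cap\Z^\rho)~\subseteq~\varphi'(C'\cap\Lambda)~\subseteq~\varphi((1+\rho s)C\cap\Z^\rho)~.$$
Since $\varphi'$ is one-to-one on $C'\cap\Lambda$, Lemma \ref{lm:cover} gives $|C'\cap\Lambda|\le(10\rho s)^\rho2^\ell n$.

Let $v_i\in\Lambda$ be linearly independent vectors that attain the successive minima $\lambda_i$ of $C'$, and put $N_i=\lfloor1/(\rho\lambda_i)\rfloor$. The set $Q_0$ of integer combinations $\sum x_iv_i$ with $|x_i|\le N_i$ lies in $C'$. As $4/\lambda_i+1\le5\rho(2N_i+1)$, inequality (\ref{eq:henk}) gives $|2C'\cap\Lambda|\le(10\rho)^\rho|Q_0|$. A maximal family of disjoint translates of $Q_0$ centered in $C'\cap\Lambda$ therefore has at most $(10\rho)^\rho$ members. The concentric translates of $Q_0-Q_0$ cover $C'\cap\Lambda$.

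Discard the indices with $N_i=0$, and set $\psi(x)=\varphi'(\sum x_iv_i)$. Then (i) holds. Property (ii) follows from $|Q(s)|\le s^\rho|C'\cap\Lambda|$, and (iii) follows from $2^\ell(10\rho)^\rho\le T$.
\end{proof}

Next we pass to a part of $A$ that lies in a single box. To preserve the constant, the ratio $K$ may grow only by a factor of $2^{o(L)}$.

\begin{lemma}\label{lm:lift}
There are a box $Q\subseteq\Z^r$, a set $\hat A\subseteq Q$, and an affine map that sends $\hat A$ one-to-one into $A$, such that
$$|Q|\le2^Rn,\qquad|\hat A|\ge2^{-R}n,\qquad|\hat A+\hat A|\le2^{o(L)}K|\hat A|~.$$
\end{lemma}

\begin{proof}
For $0\le i\le J$ let $P_i=2^{-i}\psi(Q(4^{i+1}))$. These sets are symmetric and increasing, and
\begin{equation}\label{eq:half}
\tfrac12(P_i+P_i+P_i+P_i)~\subseteq~P_{i+1}~.
\end{equation}
For $a\in A$ write $A_i(a)=A\cap(a+P_i)$. By Lemma \ref{lm:box}(iii), at least $n/2$ points $a$ satisfy $|A_0(a)|\ge n/(2T)$. For each of them there is $i<J$ with
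$$|A_{i+1}(a)|\le\Gamma\,|A_i(a)|,\qquad\mbox{where }\Gamma=(2T)^{1/J}=2^{o(L)}~.$$
One index $i$ serves a set $A'$ of at least $n/(2J)$ such points. Let $A''$ be a maximal subset of $A'$ in which no two distinct points differ by an element of $P_{i+1}$. The sets $A_{i+1}(a)$, $a\in A''$, cover $A'$. Hence $\sum_{a\in A''}|A_i(a)|\ge n/(2J\Gamma)$.

By (\ref{eq:half}), the sets $A_i(a)+A_i(a)$, $a\in A''$, are disjoint subsets of $A+A$. So for some $a\in A''$,
$$|A_i(a)+A_i(a)|~\le~2J\Gamma K\,|A_i(a)|~.$$
Let $Q=Q(4^{i+1})$ and $\hat A=\{x\in Q:a+2^{-i}\psi(x)\in A\}$. Since $4^{i+2}\le s$, the map $\psi$ is one-to-one on $Q+Q$. Thus $|\hat A|=|A_i(a)|\ge n/(2T)$ and $|\hat A+\hat A|=|A_i(a)+A_i(a)|$.
\end{proof}

The Brunn--Minkowski factor comes from compressions, as in \cite{BL,GT}.

\begin{lemma}\label{lm:bm}
Let $Z\subseteq\prod_{i=1}^r\{0,\ldots,M_i-1\}$, where $M_i\le M$ for all $i>k$, and let $D\ge0$. If $|Z|\ge2^{r+1}M_1\cdots M_k\,M^D$, then $|Z+Z|\ge2^{D-1}|Z|$.
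\end{lemma}

\begin{proof}
Fix a coordinate direction. On each line in this direction, replace the points of $Z$ by the initial segment $0,1,2,\ldots$ of the same size. This does not increase $|Z+Z|$, because non-empty sets of integers satisfy $|F+F'|\ge|F|+|F'|-1$, with equality for initial segments. Repeating this operation, we may assume that $Z$ is a down-set.

For $z\in Z$, let $e$ be any $0/1$ vector whose support is contained in that of $z$. Then $2z-e=z+(z-e)$ lies in $Z+Z$, and it determines both $z$ and $e$. At most $2^rM_1\cdots M_kM^D$ points of the box have support of size at most $D$. So at least half of the points of $Z$ contribute more than $2^D$ sums each.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate the box of Lemma \ref{lm:lift} and order its coordinates, so that $Q=\prod_{i=1}^r\{0,\ldots,M_i-1\}$ with $M_1\ge\cdots\ge M_r$.

If an integer point is a convex combination of some integer points, then it is a rational convex combination of them. Since $k+1\le(\log n)^\eta$, no point of $\hat A$ lies in the convex hull of at most $k+1$ others. By Carath\'eodory's theorem, $\hat A$ meets every $k$-dimensional affine subspace in a set in convex position. In particular, each line contains at most two points of $\hat A$.

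As $|\hat A|\ge2^{-2R}|Q|$, it follows that $\log M_1\le2R+1$, and so $k\log M_1=o(L^2)$. On the other hand, $\log|Q|\ge L^2-R$. Hence $r>k$, and the number $M=M_k$ satisfies
$$\log M~\ge~(1-o(1))L^2/r~\ge~L^{1-\beta}/2~\ge~k^2~.$$

Assign to $x\in Q$ the index
$$(\lfloor x_1/M\rfloor,\ldots,\lfloor x_k/M\rfloor,x_{k+1},\ldots,x_r)~.$$
A \emph{cell} is the set of points of $\hat A$ with a given index. There are at most $2^k|Q|/M^k$ indices. So the cells with fewer than $m_0=2^{-k-1-2R}M^k$ points contain at most half of $\hat A$. The sizes of the other cells lie in at most $L^2$ dyadic ranges. Hence there are a number $m$, $m_0\le m\le M^k$, and a set $Z\subseteq Q$ of indices, such that each cell indexed by $Z$ has at least $m$ points, and
\begin{equation}\label{eq:mZ}
m\,|Z|~\ge~|\hat A|/(4L^2)~.
\end{equation}
Since $k^c\log M\ge L^{1+9\beta}/4$, we have $m_0\ge(2M)^{k-k^c}$.

Let $U,V$ be two cells indexed by $Z$, viewed as subsets of $\Z^k$. Apply Theorem \ref{thm:rect} with $X=U+V$, $Y=-V$, and side $2M$. The $|U||V|$ pairs $(u+v,-v)$ are distinct and have sums in $U$. Therefore
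$$|U+V|~\ge~M^{2-\eps}|U|~\ge~M^{2-\eps}m~.$$
For each $z\in Z+Z$ choose two such cells whose indices add up to $z$. A point $x$ of their sumset satisfies $Mz_i\le x_i<Mz_i+2M$ for $i\le k$, and $x_i=z_i$ for $i>k$. So $x$ arises from at most $2^k$ values of $z$, and
\begin{equation}\label{eq:two}
|\hat A+\hat A|~\ge~2^{-k}M^{2-\eps}m\,|Z+Z|~.
\end{equation}

By (\ref{eq:mZ}), $\log|Z|\ge(1-o(1))L^2$. Thus Lemma \ref{lm:bm} applies with $D=(1-\eps)L^2/\log M$. Combining it with (\ref{eq:mZ}), (\ref{eq:two}) and Lemma \ref{lm:lift}, we obtain
$$\log K~\ge~(1-\eps)\left(2\log M+\frac{L^2}{\log M}\right)-o(L)~\ge~(1-\eps)\,2\sqrt2\,L-o(L)~.$$
For large $n$ this is at least $(2\sqrt2-\eta)L$.
\end{proof}

\section{Number of Sums in a Set in Convex Position}\label{sec:rect}

It remains to prove Theorem \ref{thm:rect}. We repeatedly restrict $X$ and $Y$ to smaller ellipsoids, so that the proportion of sums that lie in $U$ grows. If the proportion starts above $M^{-2+\eps}$, it will exceed $1$ before the ellipsoids run out of integer points. The covering of a convex surface that we use is a variant of the cap covering of B\'ar\'any and Larman \cite{BaL} (see also \cite{AM}), and its size is bounded as in Dudley \cite{Dud}. The combination of a density-maximizing restriction with a high moment is in the spirit of \cite{KM}.

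Fix $\eps$ and $U$, let $k$ be large in terms of $\eps$, and set
$$\gamma=\eps/20,\qquad h=M^{-\gamma},\qquad\theta=M^{-\gamma^2}~.$$
We write $f\lesssim g$ if $f\le k^{O(k)}g$, with an absolute constant in the exponent. Since $M\ge2^{k^2}$, every such factor $k^{O(k)}$ is at most $M^{\gamma^2/6}$.

For an ellipsoid $E\subseteq\R^k$ let $I(E)=|E\cap\Z^k|$ and $I^*(E)=I(hE)$. A \emph{configuration} $(E,X,Y)$ consists of an ellipsoid and two non-empty sets of integer points, each contained in a translate of $E$. It is \emph{$a$-dense} if $|X|,|Y|\ge M^{-a}I(E)$. Its \emph{rate} is $\Prob(x+y\in U)$, where $x\in X$ and $y\in Y$ are uniform and independent.

\begin{lemma}\label{lm:step}
Let $a$ be an integer with $10/\gamma^2\le a\le\sqrt k$. Let $(E,X,Y)$ be an $a$-dense configuration of rate $p\ge M^{-2}$, with $I^*(E)>M^{a^4}$. Then there is an $a^4$-dense configuration $(E',X',Y')$ whose rate $p'$ satisfies one of the following:
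\begin{itemize}
\item[(I)] $p'\ge M^{\gamma^2/3}\,p$ and $I^*(E')\ge M^{-a^4}I^*(E)$.
\item[(II)] $p'\ge M^{\gamma-4\gamma^2}\,p$ and $I^*(E')\ge M^{-\gamma k/2-a^4}I^*(E)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rect}, given Lemma \ref{lm:step}]
Let $t=\lceil6/\gamma^2\rceil$ and $c=4^{-t-2}$. Put $a_0=\lceil k^c\rceil+1$ and $a_{l+1}=a_l^4$, so that $a_t\le k^{1/8}$. Let $E$ be the ball of radius $kM$. Then $I(E)\le M^{k+1}$ and $I^*(E)\ge M^{(1-\gamma)k}$. In particular, $(E,X,Y)$ is $a_0$-dense.

Suppose that its rate exceeds $M^{-2+\eps}$, and apply Lemma \ref{lm:step} repeatedly. A rate is at most $1$, so at any time the number of steps of type (II) is at most $(2-\eps)/(\gamma-4\gamma^2)$. Hence during the first $t$ steps the current ellipsoid satisfies
$$\log_MI^*~\ge~(1-\gamma)k-\frac{1-10\gamma}{1-4\gamma}\,k-tk^{1/8}~\ge~4\gamma k~>~a_t~.$$
Thus all $t$ steps can be carried out. Each multiplies the rate by at least $M^{\gamma^2/3}$. The final rate therefore exceeds $1$, a contradiction.
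\end{proof}

The proof of Lemma \ref{lm:step} requires four auxiliary lemmas.

\begin{lemma}\label{lm:tile}
For every ellipsoid $E'$ there is a partition of $\Z^k$ into \emph{$E'$-tiles}, each contained in a translate of $E'$, with the following property. For every ellipsoid $E\supseteq E'$, a translate of $E$ meets $\lesssim I(E)/I(E')$ tiles.
\end{lemma}

\begin{proof}
Take a maximal set of integer points no two of which differ by an element of $E'$. Assign each integer point $x$ to a member $v$ of this set with $x\in v+E'$. The sets $v+E'/2$ are disjoint, and by Lemma \ref{lm:cover} each has $\gtrsim I(E')$ integer points. If the tile of $v$ meets $z+E$, then $v+E'/2$ lies in $z+3E$, which has $\lesssim I(E)$ integer points.
\end{proof}

The next lemma raises the rate whenever many sums in $U$ are covered by ellipsoids that are rarely hit.

\begin{lemma}\label{lm:local}
Let $(E,X,Y)$ be $b$-dense. Consider finitely many points $z_\alpha$ and ellipsoids $E_\alpha\subseteq E$, with $\sum_\alpha I(E_\alpha)\le M\cdot I(E)$. Suppose that
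$$\Prob\Big(x+y\in U\cap\bigcup_\alpha(z_\alpha+E_\alpha)\Big)\ge q\ge M^{-3},\qquad\sum_\alpha\Prob(x+y\in z_\alpha+5E_\alpha)\le\mu~.$$
Then for some $\alpha$ there is a $(2b+5)$-dense configuration $(E_\alpha,X',Y')$ of rate at least $q/(2\mu)$.
\end{lemma}

\begin{proof}
For each $\alpha$, split $X$ and $Y$ into parts according to the $E_\alpha$-tiles. Call a pair of parts $(X',Y')$ \emph{active} if $X'+Y'$ meets $z_\alpha+E_\alpha$. In this case $X'+Y'\subseteq z_\alpha+5E_\alpha$. So the sum of $|X'||Y'|$ over all $\alpha$ and all active pairs is at most $\mu|X||Y|$.

For a fixed $X'$, all its active partners meet one translate of $2E_\alpha$. By Lemma \ref{lm:tile} there are therefore $\lesssim I(E)/I(E_\alpha)$ active pairs for each $\alpha$. Every part has $\lesssim I(E_\alpha)$ points. Hence the active pairs in which one part has fewer than $M^{-2b-5}I(E_\alpha)$ points contain
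$$\lesssim~M^{-2b-5}I(E)\sum_\alpha I(E_\alpha)~\le~M^{-4}|X||Y|$$
pairs $(x,y)$ in total. The other active pairs thus contain at least $q|X||Y|/2$ pairs with $x+y\in U$, and one of them has rate at least $q/(2\mu)$.
\end{proof}

We now arrange that the lattice is fine relative to the ellipsoid, and that $Y$ is not concentrated on any smaller ellipsoid.

\begin{lemma}\label{lm:prep}
Let $(E,X,Y)$ be $a$-dense with rate $p\ge M^{-2}$, and let $\kappa>0$. There is an $(a+6)$-dense configuration $(B,X_1,Y_1)$ such that:
\begin{itemize}
\item[(i)] For each $x\in X_1$, at least $p|Y_1|/8$ points $y\in Y_1$ satisfy $x+y\in U$.
\item[(ii)] $I^*(B)\ge M^{-(a+4)/\kappa}I^*(E)$.
\item[(iii)] The integer points of $hB$ have the same linear span as $B$.
\item[(iv)] For every ellipsoid $E''\subseteq B$ and every point $z$,
$$\frac{|Y_1\cap(z+E'')|}{|Y_1|}~\lesssim~\frac{I(E'')}{I(B)}\left(\frac{I^*(B)}{I^*(E'')}\right)^\kappa~.$$
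\end{itemize}
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of $y\in Y$ such that $x+y\in U$ for at least $p|X|/2$ points $x\in X$. Then $|Y_0|\ge p|Y|/2\ge M^{-a-3}I(E)$. For a point $z$ and an ellipsoid $E'\subseteq E$ put
$$\Psi(z,E')~=~\frac{|Y_0\cap(z+E')|}{I(E')}\cdot I^*(E')^\kappa~.$$
This function takes finitely many values. Let $(z,E')$ maximize it, so that $\Psi(z,E')\ge M^{-a-3}I^*(E)^\kappa$.

Let $B$ be the intersection of $E'$ with the span of $hE'\cap\Z^k$. Then (iii) holds, and $I^*(B)=I^*(E')$. The set $z+E'$ meets $\lesssim I(E')/I(B)$ of the $B$-tiles. Hence $\Psi(z_1,B)\gtrsim\Psi(z,E')$ for some $z_1$. Set $Y_1=Y_0\cap(z_1+B)$. Maximality gives (iv). Moreover,
$$\frac{|Y_1|}{I(B)}\cdot I^*(B)^\kappa~\ge~M^{-a-3}\,k^{-O(k)}\,I^*(E)^\kappa~.$$
As $I^*(B)\le I^*(E)$, this implies $|Y_1|\ge M^{-a-4}I(B)$. As $|Y_1|\lesssim I(B)$, it also implies (ii).

At least a fraction $p/2$ of the pairs in $X\times Y_1$ have sums in $U$. Split $X$ according to the $B$-tiles. The parts with fewer than $M^{-a-3}I(B)$ points contain $\lesssim M^{-3}|X|$ points in total, which is less than $p|X|/4$. So there is a part $X'$ with at least $M^{-a-3}I(B)$ points, such that at least a fraction $p/4$ of the pairs in $X'\times Y_1$ have sums in $U$. Let $X_1$ consist of the points of $X'$ that satisfy (i). Then $|X_1|\ge p|X'|/8\ge M^{-a-6}I(B)$.
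\end{proof}

The last auxiliary lemma says that thin convex shells have a small common part wherever their normals are independent. Let $\Gr(\omega_1,\ldots,\omega_j)$ denote the Gram determinant. For unit vectors it lies in $[0,1]$, and
\begin{equation}\label{eq:gram}
\Gr(\omega_1,\ldots,\omega_{i+1})~=~\Gr(\omega_1,\ldots,\omega_i)\cdot\dist(\omega_{i+1},\mathrm{span}(\omega_1,\ldots,\omega_i))^2~.
\end{equation}

\begin{lemma}\label{lm:shell}
Let $B$ be the unit ball of a Euclidean space. Let each of $F_1,\ldots,F_j$ be a maximum of finitely many affine functions with unit gradients. Let $G=\{v\in3B:|F_i(v)|\le\delta\mbox{ for all }i\}$. Then
$$\int_G\Gr(\nabla F_1(v),\ldots,\nabla F_j(v))\,dv~\le~(2\delta)^j\,\Vol((j+3)B)~.$$
\end{lemma}

\begin{proof}
Let $G_0$ be the part of $G$ where the gradients exist and are linearly independent. On $G_0\times[0,1]^j$ define
$$\Theta(v,\lambda)~=~\Big(v+\sum_i\lambda_i\nabla F_i(v),\ F_1(v),\ldots,F_j(v)\Big)~.$$
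Suppose that $\Theta(v,\lambda)=\Theta(v',\lambda')$. Since $F_i(v)=F_i(v')$, convexity gives
$$\ip{\nabla F_i(v)}{v'-v}~\le~0~\le~\ip{\nabla F_i(v')}{v'-v}~.$$
Also, $v'-v=\sum\lambda_i\nabla F_i(v)-\sum\lambda_i'\nabla F_i(v')$. Taking the inner product with $v'-v$ gives $v=v'$, and then $\lambda=\lambda'$. So $\Theta$ is one-to-one.

The map $\Theta$ is piecewise affine. If $V$ is the matrix whose columns are the gradients, its linear part is $\left(\begin{smallmatrix}\mathrm{Id}&V\\V^T&0\end{smallmatrix}\right)$, whose determinant has absolute value $\det(V^TV)$. The image of $\Theta$ lies in $(j+3)B\times[-\delta,\delta]^j$. Comparing volumes proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:step}]
Let $j=a^2\le k$. Apply Lemma \ref{lm:prep} with $\kappa=1/(2j)$. Then
\begin{equation}\label{eq:size}
I^*(B)~\ge~M^{-2a^2(a+4)}I^*(E)~\ge~M^{-3a^3}I^*(E)~>~1~.
\end{equation}
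So the span $W$ of $B$ is non-zero. We translate $X_1$ and $Y_1$ by integer vectors so that both contain the origin, and translate $U$ by the sum of these vectors. (The translations are undone at the end.) Now $X_1,Y_1\subseteq2B$.

From here on we work in $W$, with the inner product whose unit ball is $B$. Let $P$ be the Voronoi cell of the lattice $W\cap\Z^k$, and normalize volume so that $\Vol(P)=1$. By Lemma \ref{lm:prep}(iii), $P\subseteq khB$. For every ellipsoid $E''\subseteq W$ with $hB\subseteq O(k)\cdot E''$, and in particular for $B$, we have
\begin{equation}\label{eq:vol}
\Vol(E'')~\lesssim~I(E'')~\le~\Vol(E''+P)~\lesssim~\Vol(E'')~.
\end{equation}
The first inequality follows from Lemma \ref{lm:cover}, because some translate of $E''$ has at least $\Vol(E'')$ integer points.

Let $U_1=U\cap4B$. For a unit vector $\omega$ define the \emph{depth}
$$g_\omega(z)~=~\max_{u\in U_1}\ip\omega{u-z}~.$$
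Since $U_1$ is in convex position, each $u\in U_1$ has a unit vector $\omega_u\in W$ with $g_{\omega_u}(u)=0$. Put
$$F=\max_{u\in U_1}(-g_{\omega_u}),\qquad\Sigma=\{z\in4B\cap\Z^k:|F(z)|\le h\}~.$$
The function $F$ is convex and $1$-Lipschitz, and it vanishes on $U_1$.

\medskip\noindent\textbf{A common subspace for the normals.}
For $\xi\in P$ and $z\in\Sigma$ let $\omega(z)=\nabla F(z+\xi)$. For almost every $\xi$ all these unit vectors are defined. Since $|F(z+\xi)|\le2kh$, we have
\begin{equation}\label{eq:depth}
g_{\omega(z)}(z)~\le~3kh~.
\end{equation}
For $x\in X_1$ let $\Sigma_x=\Sigma\cap(x+Y_1)$. Put $\Delta_0(x)=1$ and
$$\Delta_i(x)~=~|Y_1|^{-i}\sum_{z_1,\ldots,z_i\in\Sigma_x}\Gr(\omega(z_1),\ldots,\omega(z_i))~.$$
Apply Lemma \ref{lm:shell} with $\delta=2kh$ and $F_l(v)=F(v+y_l)$, and average over $y_1,\ldots,y_j\in Y_1$. The cells $x+P$, $x\in X_1$, lie in $3B$ and do not overlap. Hence, by (\ref{eq:vol}), we can fix $\xi$ so that
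$$\sum_{x\in X_1}\Delta_j(x)~\lesssim~h^jI(B)~\le~h^jM^{a+6}|X_1|~.$$
Let $\tau=h/\theta$. As $\theta^{-j}\ge M^{10a}$, at least half of the points $x\in X_1$ satisfy $\Delta_j(x)\le\tau^j$.

For such an $x$, let $i<j$ be the least index with $\Delta_{i+1}(x)\le\tau^{i+1}$. Then $\Delta_i(x)\ge\tau^i$ and $\Delta_{i+1}(x)\le\tau\Delta_i(x)$. Say that a tuple $(z_1,\ldots,z_i)\in\Sigma^i$ \emph{serves} $x$ if the subspace $H=\mathrm{span}(\omega(z_1),\ldots,\omega(z_i))$ satisfies
$$|Y_1|^{-1}\sum_{z\in\Sigma_x}\dist(\omega(z),H)^2~\le~2\tau~.$$
By (\ref{eq:gram}) and Markov's inequality, the tuples that serve $x$ contribute at least half of $\Delta_i(x)$. So there are at least $\frac12(\tau|Y_1|)^i$ of them. Since $|\Sigma|\le M^{a+7}|Y_1|$ and $\tau\ge M^{-1}$, they form a fraction at least $\frac12M^{-(a+8)i}$ of $\Sigma^i$.

Choose the most common value of $i$, and then the tuple that serves the most points. We obtain a subspace $H$ of dimension less than $j$, and a set $X_2\subseteq X_1$ with
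$$|X_2|~\ge~\frac1{4j}M^{-(a+8)(j-1)}|X_1|~\ge~M^{-(a+8)j}|X_1|~,$$
all of whose points are served by this tuple. The configuration $(B,X_2,Y_1)$ is $2a^3$-dense. By Lemma \ref{lm:prep}(i), its rate is at least $p/8$. All probabilities below refer to this configuration. By Markov's inequality,
\begin{equation}\label{eq:rare}
\Prob\big(x+y\in\Sigma\mbox{ and }\dist(\omega(x+y),H)\ge\theta\big)~\le~2h\theta^{-3}~.
\end{equation}

Call $u\in U_1$ \emph{flat} if $g_\omega(u)\le17\theta$ for some unit vector $\omega\in H$. With probability at least $p/16$ the sum $x+y$ is a flat point of $U_1$, or with probability at least $p/16$ it is a non-flat point of $U_1$. In both cases we will apply Lemma \ref{lm:local} with $b=2a^3$. Note that $2b+5\le a^4$.

\medskip\noindent\textbf{Case 1: flat points.}
Let $e=\dim H$, so that $1\le e<j$. Let $E'$ be obtained from $B$ by contracting the directions of $H$ by the factor $\theta$. By (\ref{eq:vol}) and Lemma \ref{lm:cover},
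\begin{equation}\label{eq:flat}
I(E')\lesssim\theta^eI(B),\qquad I^*(E')\gtrsim\theta^eI^*(B)~.
\end{equation}
Choose a maximal set of flat points $z_\alpha$ no two of which differ by an element of $E'$. The sets $z_\alpha+E'$ cover all flat points, and the sets $z_\alpha+E'/2$ are disjoint.

Let $F_H$ be the maximum of $-g_\omega$ over all unit vectors $\omega\in H$. The sets $z_\alpha+E'/2$ lie in the region $\{z\in5B:|F_H(z)|\le18\theta\}$. The function $F_H$ is convex, and has a unit gradient almost everywhere. Its level sets inside $5B$ are convex surfaces, so their area is at most that of the boundary of $5B$. By the coarea formula the region has volume $\lesssim\theta\,\Vol(B)$. Hence there are $\lesssim\theta^{1-e}$ points $z_\alpha$. In particular, $\sum_\alpha I(E')\lesssim I(B)$.

By Lemma \ref{lm:cover}, Lemma \ref{lm:prep}(iv) and (\ref{eq:flat}), a translate of $5E'$ contains a fraction $\lesssim\theta^{e-e\kappa}\le\theta^{e-1/2}$ of $Y_1$. Therefore
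$$\sum_\alpha\Prob(x+y\in z_\alpha+5E')~\lesssim~\theta^{1/2}~.$$
Lemma \ref{lm:local} gives an $a^4$-dense configuration with ellipsoid $E'$ and rate $\gtrsim p\,\theta^{-1/2}$. By (\ref{eq:size}) and (\ref{eq:flat}), it satisfies (I).

\medskip\noindent\textbf{Case 2: non-flat points.}
Let $\Omega=\mathrm{conv}(U_1)+hB\subseteq5B$. On $\Omega$ every depth $g_\omega$ is at least $-h$, and so $F\le h$. Let $\Phi$ and $D_u$ be the barrier and the Dikin ellipsoids of $\Omega$. For $u\in U_1$ we have $u+hB\subseteq\Omega$. By (B1), (B4) and (B5),
$$|\nabla\Phi(u)|\le\vartheta/h,\qquad hB\subseteq3\vartheta D_u,\qquad D_u\subseteq5B~.$$
Put $E_u=D_u/10$. Then $E_u\subseteq B$, and (\ref{eq:vol}) applies to $E_u$.

Choose a maximal set $U_2$ of non-flat points such that the sets $u+D_u/40$, $u\in U_2$, are disjoint. It has four properties.

First, the sets $u+E_u$, $u\in U_2$, cover all non-flat points. Indeed, for a non-flat $u'$ the set $u'+D_{u'}/40$ meets $u+D_u/40$ for some $u\in U_2$. Applying (B2) at a common point gives $D_{u'}\subseteq2D_u$. So $u'-u\in\frac3{40}D_u$.

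Second, every point $z$ lies in at most $81^k$ of the sets $u+5E_u=u+D_u/2$. Indeed, for such $u$, (B2) gives $\frac12D_u\subseteq D_z\subseteq2D_u$. So these points $u$ lie in $z+D_z$, and the sets $u+D_z/80$ are disjoint. By (\ref{eq:vol}) it also follows that $\sum_{u\in U_2}I(E_u)\lesssim I(B)$.

Third, $|U_2|\lesssim h^{-k/2}$. Indeed, distinct $u,u'\in U_2$ satisfy $\|u'-u\|_u>1/40$. By (B3),
$$\big|(u'+h\nabla\Phi(u'))-(u+h\nabla\Phi(u))\big|^2~\ge~2h\,\ip{\nabla\Phi(u')-\nabla\Phi(u)}{u'-u}~\ge~h/820~.$$
All the points $u+h\nabla\Phi(u)$ lie in $(4+\vartheta)B$, and the claim follows by comparing volumes.

Fourth, let $u\in U_2$, and let $z\in4B$ be an integer point of $u+D_u/2$. We claim that $z\in\Sigma$ and $\dist(\omega(z),H)\ge\theta$. By (B1), the points $z$, $2u-z$ and $2z-u$ lie in $\Omega$. Thus
$$h~\ge~F(z)~\ge~2F(u)-F(2u-z)~\ge~-h~,$$
and so $z\in\Sigma$. Write $\omega=\omega(z)$. Since $g_\omega$ is affine, (\ref{eq:depth}) gives
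$$g_\omega(u)~=~2g_\omega(z)-g_\omega(2z-u)~\le~7kh~\le~\theta~.$$
If $\dist(\omega,H)<\theta$, then some unit vector $\omega'\in H$ is within $2\theta$ of $\omega$. As $U_1$ has diameter at most $8$, we get $g_{\omega'}(u)\le17\theta$. This is impossible, because $u$ is not flat.

The second and the fourth properties, together with (\ref{eq:rare}), yield
$$\sum_{u\in U_2}\Prob(x+y\in u+5E_u)~\lesssim~h\theta^{-3}~.$$
Now discard the points $u\in U_2$ with $\Vol(E_u)<M^{-a-9}h^{k/2}\,\Vol(B)$. By the third property, Lemma \ref{lm:cover} and (\ref{eq:vol}), the discarded sets $u+E_u$ contain $\lesssim M^{-a-9}I(B)\le M^{-3}|Y_1|$ integer points in total. So $x+y$ lies in their union with probability at most $p/32$.

Apply Lemma \ref{lm:local} to the remaining sets $u+E_u$, with $q=p/32$. We obtain an $a^4$-dense configuration with an ellipsoid $E_u$ and rate $\gtrsim p\,h^{-1}\theta^3=p\,M^{\gamma-3\gamma^2}$. By Lemma \ref{lm:cover},
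$$I^*(E_u)~\gtrsim~M^{-a-9}h^{k/2}\,I^*(B)~.$$
Together with (\ref{eq:size}), this gives (II).
\end{proof}

\section{Conclusion}

We have shown that, up to the $o(1)$ term in the exponent, the spheres of Behrend have the smallest sumsets of all sets in convex position, and give the largest progression-free sets of convex type.

Theorem \ref{thm:main} forbids convex combinations of $(\log n)^\eta$ points. If only midpoints are forbidden, its conclusion is false by \cite{EHPS}. We do not know what happens when all convex combinations of two points are forbidden, which is the notion of convex independence in \cite{Elk}. The constant $2\sqrt2$ in this case would imply that, for $y\approx2^{k/2}$, a subset of $\{1,\ldots,y\}^k$ with no collinear triple has density at most $y^{-2+o(1)}$. Counting along lines gives only $2/y$. The question of whether $\log(N/\nu(N))$ has order $\sqrt{\log N}$ also remains open.

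\end{document}
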